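# Multiple Access Channel with Noncausal and Noisy Cribbing Encoders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far the capacity theorem for the multiple access channel (MAC) with partial cribbing extends. When the cribbed signal is a deterministic function of the input, we find the capacity region for every amount of look-ahead, including noncausal cribbing. Look-ahead never improves on causal cribbing, and an exponential strong converse holds. When the cribbed signal is noisy, we prove that the capacity region has no single-letter characterization with bounded auxiliary alphabets. This holds even if only one encoder has a message. In particular, the capacity of the general discrete memoryless relay channel has no such characterization.

## I. Introduction

Willems and van der Meulen [1] found the capacity region of a MAC whose encoders overhear each other perfectly. Permuter and Asnani [2] let each encoder overhear only a deterministic function of the other's input. They solved the strictly causal and causal cases, and left open noncausal cribbing and noisy cribbing. We address both questions.

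- *Noncausal cribbing.* Theorem 1 extends the main theorem of [2] to every look-ahead and replaces its weak converse by an exponential strong converse.
- *Noisy cribbing.* Theorem 2 shows that once the cribbed signal may be noisy, no formula of the usual kind describes the capacity region.

Partial cribbing has been combined with conferencing [3] and with channel states [4], [5]. Noncausal partial cribbing was treated in [6] when the cribbing encoder has no private message. For noisy cribbing, inner and outer bounds appear in [7], which also discusses the close connection with the relay channel [8]. A formula for the relay capacity was recently proposed in [9] and refuted in [10].

Closest to Theorem 2 is the work of Agarwal [11], who ruled out a class of finite-letter formulas for channels with memory. Our channels are memoryless. Li [12] gave formulas for the capacity of general networks using auxiliary variables of unbounded cardinality. Theorem 2 shows that for the relay channel the cardinalities in any such formula cannot be bounded.

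The proof of Theorem 1 combines a change of measure [13], a sequential version of wringing [14] based on dependence balance [15], and the functional representation lemma. For Theorem 2 we construct channels in which the second encoder helps by describing the receiver's noise, as in [16]. Doing so without waste requires an exchange of symbols that steers two posterior distributions into a target set. We analyze the exchange with separately convex functions, a tool from [17], [18]; see [19] for semialgebraicity results on related hulls. The exchange succeeds for an infinite discrete set of parameter values. By a theorem of Wilkie [20], no single-letter formula can single out such a set.

Section II states the results. Sections III and IV prove Theorem 1. Section V constructs the noisy channels and reduces Theorem 2 to a converse and an achievability statement, proved in Sections VI and VII. Section VIII lists open questions.

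## II. Problem Definition and Main Results

All alphabets are finite and logarithms are to base 2. The messages $M_1,M_2$ are independent and uniform, with rates $R_1,R_2$. The channel $P(y|x_1,x_2)$ is memoryless, and the cribbed signals are $Z_{l,i}=g_l(X_{l,i})$. Achievable rates and the capacity region are defined through the average probability of error.

**Definition 1.** A code of length $n$ consists of a decoder and encoders of one of the forms

$$
\begin{aligned}
\text{Case A:}\quad &X_{1,i}=f_{1,i}(M_1,Z_2^{i-1}), &&X_{2,i}=f_{2,i}(M_2,Z_1^{i-1}),\\
\text{Case B}_d\text{:}\quad &X_{1,i}=f_{1,i}(M_1,Z_2^{i-d-1}), &&X_{2,i}=f_{2,i}(M_2,Z_1^{i+d}).
\end{aligned}
$$

Here $d\in\{0,1,\dots,\infty\}$, and superscripts are truncated to the range $0,\dots,n$.

Case B$_0$ is Case B of [2]. The delay $d+1$ is the smallest that avoids a circular definition. Case B$_\infty$ is noncausal cribbing. In that case Encoder 1 observes nothing, and we take $g_2$ to be constant.

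Consider the inequalities

$$
\begin{aligned}
R_1&\le H(Z_1|U)+I(X_1;Y|X_2,Z_1,U),\\
R_2&\le H(Z_2|Z_1,U)+I(X_2;Y|X_1,Z_2,U),\\
R_1+R_2&\le H(Z_1,Z_2|U)+I(X_1,X_2;Y|Z_1,Z_2,U),\\
R_1+R_2&\le I(X_1,X_2;Y).
\end{aligned}\tag{1}
$$

Let $\mathcal R_A$ be the closure of the set of nonnegative pairs satisfying (1) for some $P(u)P(x_1|u)P(x_2|u)$. Define $\mathcal R_B$ likewise with $P(u)P(x_1|u)P(x_2|z_1,u)$. The second inequality is written as in [4]; the 2011 version of [2] has $H(Z_2|U)$ in place of $H(Z_2|Z_1,U)$.

**Theorem 1 (Capacity region and strong converse).** The capacity region is $\mathcal R_A$ in Case A, and $\mathcal R_B$ in Case B$_d$ for every $0\le d\le\infty$. For every rate pair outside the region there is $c>0$ such that every code of length $n$ is decoded correctly with probability at most $2^{-cn}$.

**Definition 2.** In the two noisy models below, the channel is memoryless and cribbing is strictly causal.

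- Case C: Encoder 1 observes $Z_2=X_2$, Encoder 2 observes $Z_1$, and the channel is $P(z_1|x_1)P(y|x_1,x_2,z_1)$.
- Case D: Encoder 1 observes nothing, Encoder 2 observes $Z_1$, and the channel is $P(y,z_1|x_1,x_2)$.

Let $C$ be the largest $R_1$ such that $(R_1,0)$ lies in the capacity region. In Case D, $C$ is the capacity of the relay channel.

**Definition 3.** A subset of $\mathbb R^k$ is *definable* if it is described by a finite formula built from real constants, addition, multiplication, logarithms, inequalities, logical connectives, and quantifiers over real variables. A function is definable if its graph is.

Fix the channel alphabets, and consider an expression in finitely many random variables whose alphabets are bounded in terms of the channel alphabets. It may use entropies, Markov conditions, maxima, minima, unions, intersections, closures and convex hulls. Every such expression is definable as a function of the transition probabilities. The same holds for its $k$-letter version with any fixed $k$.

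**Theorem 2 (No single-letter characterization).** In each of Cases C and D there are finite alphabets on which $C$ is not a definable function of the transition probabilities. Hence neither the capacity region with noisy cribbing nor the capacity of the relay channel has a single-letter characterization with bounded auxiliary alphabets.

## III. Converse

Take a code that is decoded correctly with probability at least $2^{-n\epsilon}$, where $0<\epsilon<1$. In this section $o(1)$ tends to zero with $\epsilon$, uniformly in $n$, $d$ and the code.

Condition the law of $(M_1,M_2,Y^n)$ on correct decoding, and compute all quantities under the new law. Then $H(M_1,M_2|Y^n)=0$. The divergence from the original law is at most $n\epsilon$, so the chain rule gives

$$H(M_1,M_2)\ge n(R_1+R_2-\epsilon),\tag{2}$$

$$\sum_i E\,D\big(P_{Y_i|M_1,M_2,Y^{i-1}}\,\big\|\,P(\cdot|X_{1,i},X_{2,i})\big)\le n\epsilon.\tag{3}$$

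From (2), $I(M_1;M_2)\le n\epsilon$ and $H(M_1|M_2)\ge n(R_1-\epsilon)$, and symmetrically for $M_2$.

Using independent coins, let $E_i=(X_{1,i},X_{2,i})$ with probability $\sqrt\epsilon$, and let $E_i$ be an erasure otherwise. Then $H(E_i)=o(1)$. Define

$$G_i=(Z_1^{i+d},Z_2^{i-1},E^{i-1}),$$

with $d=-1$ in Case A. Given $G_i$, the input $X_{l,i}$ is a function of $M_l$.

For any functions $a,b$,

$$I(M_1;M_2)\ge I(a(M_1);b(M_2))+I(M_1;M_2|a(M_1),b(M_2)).$$

Apart from the coins, each new symbol in $G_{i+1}$ is a function of one message and the preceding symbols. Therefore

$$I(M_1;M_2|G_{i+1})\le I(M_1;M_2|G_i)-\sqrt\epsilon\, I(X_{1,i};X_{2,i}|G_i).$$

Since $G_1$ is a function of $M_1$, summing gives

$$\frac1n\sum_i I(X_{1,i};X_{2,i}|G_i)\le\sqrt\epsilon.\tag{4}$$

Put $\lambda_i=H(Z_{1,i}|G_i)$ in Case A and $\lambda_i=H(Z_{1,i})$ in Case B$_d$. Put $\eta_i=H(Y_i|M_1,M_2,Y^{i-1})$. Then

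$$
\begin{aligned}
n(R_1-\epsilon)&\overset{(a)}\le H(G_{n+1}|M_2)+I(M_1;Y^n|M_2,G_{n+1})\\
&\overset{(b)}\le\sum_i\big[\lambda_i+H(Y_i|X_{2,i},Z_{1,i},G_i)-\eta_i+o(1)\big].
\end{aligned}
$$

Step (a) holds because $Y^n$ determines $M_1$. Step (b) holds because $X_{2,i}$ and $Z_{2,i}$ are functions of $(M_2,G_i)$, and the coins are independent of $(M_1,M_2,Y^n)$. In the same way,

$$
\begin{aligned}
nR_2&\le\sum_i\big[H(Z_{2,i}|Z_{1,i},G_i)+H(Y_i|X_{1,i},Z_{2,i},G_i)-\eta_i+o(1)\big],\\
n(R_1+R_2)&\le\sum_i\big[\lambda_i+H(Z_{2,i}|Z_{1,i},G_i)+H(Y_i|Z_{1,i},Z_{2,i},G_i)-\eta_i+o(1)\big],\\
n(R_1+R_2)&\le\sum_i\big[H(Y_i)-\eta_i+o(1)\big].
\end{aligned}
$$

Let $Q$ be an independent uniform time index, and set $G=(Q,G_Q)$. By (3), (4) and Pinsker's inequality, the law of $(G,X_{1,Q},X_{2,Q},Y_Q)$ is within $o(1)$ in total variation of

$$P(g)P(x_1|g)P(x_2|g)P(y|x_1,x_2).\tag{5}$$

Entropy is uniformly continuous on a fixed simplex, so passing to (5) changes each averaged entropy by $o(1)$. By (3), the average of $\eta_i$ is $H(Y|X_1,X_2)+o(1)$ under (5).

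In Case A we obtain (1), up to $o(1)$, with $U=G$.

In Case B$_d$ we obtain (1) with $U=G$, except that $Z_1$ is now a function of $G$ and the average of $\lambda_i$ is bounded by $H(Z_1)$. Thus the first and third bounds contain the extra term $H(Z_1)$. By the functional representation lemma [21, App. B], there is a finite random variable $U$ such that:

- $U$ is independent of $Z_1$;
- $G$ is a function of $(U,Z_1)$;
- $U-G-(X_1,X_2,Y)$ is a Markov chain.

Conditioning on $(U,Z_1)$ has the same effect on $(X_1,X_2,Y)$ as conditioning on $G$, and $H(Z_1|U)=H(Z_1)$. So (1) holds up to $o(1)$ for this $U$. Moreover, $X_1$ and $X_2$ are independent given $(U,Z_1)$, which is the factorization in $\mathcal R_B$.

In both cases $(R_1,R_2)$ lies within $o(1)$ of a closed region. For a pair outside that region, $\epsilon$ is therefore bounded below by a positive constant. ∎

## IV. Achievability Proof of Theorem 1

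The regions $\mathcal R_A$ and $\mathcal R_B$ are achievable in Cases A and B$_0$, respectively; see [2], and [4, Theorems 4 and 5] with constant states.

For finite $d$, interleave $d+1$ copies of a code for Case B$_0$. Successive symbols of one copy are $d+1$ positions apart, so Encoder 1 has the observations it needs. The rates are unchanged, and the error probability grows by a factor of at most $d+1$.

For $d=\infty$, the signal $Z_2$ is constant, and a code for Case B$_0$ can be used directly. ∎

## V. Noisy Cribbing

### A. A target set for two posteriors

Fix $\theta=1/18$ and $s\in(0,1/4]$. Call $s$ *dyadic* if $s\in\{1/4,1/8,\dots\}$. The polynomial $f_s(x)=(x-s)(x-s/2)$ satisfies $f_s(2^{-k})\ge0$ for all integers $k\ge0$ exactly when $s$ is dyadic. Define

$$\omega_k=\frac14\sum_{j\ge0}(2\theta)^jf_s(2^{-k-j}),\qquad w_k=\Big(\omega_k,\ \frac{2^{-k}}3,\ 1-\omega_k-\frac{2^{-k}}3\Big).$$

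Then $|\omega_k|<1/3$, $\omega_0>0$, and

$$\omega_k-2\theta\omega_{k+1}=f_s(2^{-k})/4.\tag{6}$$

So $w_0$ is a positive probability vector. If $s$ is dyadic, every $w_k$ is a probability vector, and $w_k\ge2\theta w_{k+1}$ coordinatewise.

Since $\omega_k$ is a polynomial of degree two in $2^{-k}$, we have $w_k=w+2^{-k}w'+4^{-k}w''$ with $w,w',w''$ linearly independent. Hence there is a unique matrix $\Gamma$ with $\Gamma w_k=w_{k+1}$ for all $k$. Its eigenvalues are $1,1/2,1/4$, and its entries are rational functions of $s$.

Let $e_0=(2,1,1)/4$, $e_1=(1,2,1)/4$ and $e_2=(1,1,2)/4$. Every $p\in\mathbb R^9$ has a unique expansion

$$p=e_0\otimes v_0+e_1\otimes v_1+e_2\otimes v_2,\qquad v_j\in\mathbb R^3.$$

Define five subspaces:

$$
\begin{aligned}
L_0&=\{v_0=v_2=0\}, &L_1&=\{v_1+\theta\Gamma v_0=0,\ v_2=0\},\\
L_4&=\{v_0=v_1=0\}, &L_3&=\{v_2+\theta\Gamma v_0=0,\ v_1=0\},\\
L_2&=\{v_0+\theta v_1+\theta v_2=0\}.
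\end{aligned}
$$

Let $\mathcal P$ be the probability simplex in $\mathbb R^9$, and set

$$\alpha=\tfrac12(e_1+e_2)\otimes w_0,\qquad \mathcal K=\bigcup_{\sigma=0}^4(\mathcal P\cap L_\sigma)\times\{\sigma/4\}.$$

**Lemma 3.** If $s$ is not dyadic, there is a continuous function $\Phi\ge0$ on $\mathcal P\times[0,1]$ that is convex in each argument separately, vanishes on $\mathcal K$, and satisfies $\min_q\Phi(\alpha,q)>0$.

*Proof.* Let $\tau(v)=\max\{0,(2\theta\Gamma v-v)_1\}$, where the subscript denotes the first coordinate. Put

$$\psi(v)=\sum_{k\ge0}(\theta^2/2)^k\,\tau(\Gamma^kv).$$

The powers of $\Gamma$ are bounded. So $\psi$ is nonnegative, convex, Lipschitz and positively homogeneous, and

$$\psi(v)=\tau(v)+(\theta^2/2)\psi(\Gamma v).\tag{7}$$

Define convex functions of $p$ by

$$
\begin{aligned}
\phi_0&=\Lambda'(\|v_0\|+\|v_2\|),\\
\phi_1&=\tau(v_0)+(\theta/2)\psi(v_1+\theta\Gamma v_0)+\Lambda\|v_2\|,\\
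\phi_2&=\psi(v_0+\theta v_1+\theta v_2),\\
\phi_3&=\tau(v_0)+(\theta/2)\psi(v_2+\theta\Gamma v_0)+\Lambda\|v_1\|,\\
\phi_4&=\Lambda'(\|v_0\|+\|v_1\|).
\end{aligned}
$$

When $v_1=v_2=0$, (7) gives $\phi_1=\phi_2=\phi_3$. By the Lipschitz property, $2\phi_2\le\phi_1+\phi_3$ everywhere if $\Lambda$ is large. When $v_0=v_2=0$, we have $2\phi_1=\phi_2$. Hence $2\phi_1\le\phi_0+\phi_2$ everywhere if $\Lambda'$ is then chosen large. Symmetrically, $2\phi_3\le\phi_2+\phi_4$.

Let $\Phi(p,\cdot)$ interpolate linearly between the values $\phi_\sigma(p)$ at the points $\sigma/4$. It is convex in $p$, and the three inequalities make it convex in $q$.

The functions $\phi_0,\phi_2,\phi_4$ vanish on their subspaces. If $p\in\mathcal P\cap L_1$, then $p=e_0\otimes v_0-\theta e_1\otimes\Gamma v_0$. Its second block of three coordinates is $(v_0-2\theta\Gamma v_0)/4$, which must be nonnegative. So $\tau(v_0)=0$ and $\phi_1(p)=0$. The third block gives the same conclusion for $L_3$.

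At $\alpha$ we have $v_0=0$ and $v_1=v_2=w_0/2$, so $\phi_0,\phi_1,\phi_3,\phi_4$ are positive. Finally, $\phi_2(\alpha)=\theta\psi(w_0)>0$ by (6). ∎

### B. The channel

The channel has parameters $s$, $\delta\in(0,1/2]$ and $\rho\in(0,1)$. Its alphabets do not depend on them. Put $m=18\cdot9\cdot32$.

*Inputs.* Encoder 2 sends a *selector* $J\in\{0,\dots,17\}$. We call $J=0$ "continue" and every other value "stop". Encoder 1 sends a bit $B$, five bits $A=(A_0,\dots,A_4)$ called *tags*, and $X'\in\mathbb Z_m$.

In Case C, Encoder 1 also sends $T\in\{0,1\}^3$. In Case D it sends a pair $T^{\rm c},T^{\rm s}\in\{0,1\}^3$, and we define $T=T^{\rm c}$ if $J=0$ and $T=T^{\rm s}$ otherwise.

*Noise.* A flag $F\sim\mathrm{Bern}(\rho)$ is drawn, and the slot is *active* if $F=1$. In an inactive slot, $U$ is uniform on 18 symbols and $S,N,V$ are constant. In an active slot the following are drawn independently:

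- a symbol $S\sim\alpha$;
- ten uniform bits $N=(N_{\sigma,t})$, where $0\le\sigma\le4$ and $t\in\{0,1\}$;
- a symbol $U$ whose law is the unique mixture of a fixed point mass and the uniform law on 18 symbols with

$$H(U)+H(S)=\log18-1+\delta.\tag{8}$$

The mixture exists because $H(S)\le\log9$.

In an active slot, $V$ consists of a uniform pair $(\sigma,j)\in\{0,\dots,4\}\times\{0,\dots,9\}$ and a random sign with conditional mean

$$\delta\,(-1)^{A_\sigma}u_{\sigma,j}(S,B).$$

Here $u_{\sigma,0}=B-\sigma/4$. For $j\ge1$, $u_{\sigma,j}$ depends only on $S$ and is the $j$th row of the orthogonal projection onto $L_\sigma^\perp$. Thus $|u_{\sigma,j}|\le1$, and $p\in L_\sigma$ exactly when $\langle u_{\sigma,j},p\rangle=0$ for all $j\ge1$.

*Outputs.* Let $W\in\mathbb Z_m$ be a fixed one-to-one encoding of $\big(U,S,(N_{\sigma,A_\sigma})_{\sigma=0}^4\big)$. The outputs are

$$Z_1=(F,T,U,S,N),\qquad Y=(F,J,T,X'+W,V).$$

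Write $H(V|X_1=x_1,S,F=1)=\log100-\beta$. The number $\beta$ does not depend on $x_1$: the tags only change signs, and the multiset $\{|B-\sigma/4|\}_\sigma$ is the same for both values of $B$. Hence, for every $x_1$,

$$H(W,V|X_1=x_1,F)=h_0:=\log18+\rho(4+\delta+\log100-\beta).$$

Also $H(Y|F)\le h_1:=\log18+3+\log m+\rho\log100$. Put $C^*=h_1-h_0$.

**Proposition 4.** In both Cases C and D:

1. If $s$ is not dyadic, there are $\delta\in(0,1/2]$ and $c>0$ such that $C\le C^*-c\rho$ for all $\rho$.
2. If $s$ is dyadic, then $\liminf_{\rho\to0}(C-C^*)/\rho\ge0$ for every $\delta$.

The idea is as follows. To approach $C^*$, Encoder 2 must fill its link with information about $W$. By (8), $U$ and $S$ fall short by $1-\delta$ bits per active slot. The missing bit is some $N_{\sigma,A_\sigma}$, which Encoder 2 can pick out only if it knows $A_\sigma$. But $V$ must remain uniform given the symbols $J$ and $T$. This allows a tag to become known only when the posteriors of $S$ and $B$ form a point of $\mathcal K$.

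*Proof of Theorem 2.* The transition probabilities and $C^*$ are definable functions of $(s,\delta,\rho)$. If $C$ were a definable function of the channel, the set

$$\{s\in(0,\tfrac14]:\ \forall\delta\in(0,\tfrac12]\ \ \forall\epsilon>0\ \ \exists\rho\in(0,1)\ \text{ with }\ C>C^*-\epsilon\rho\}$$

would be definable. By Proposition 4, this set is $\{1/4,1/8,\dots\}$. Wilkie's theorem [20] states that every definable subset of $\mathbb R$ is a finite union of points and intervals, a contradiction. Since $C$ is definable from the capacity region, the region is not definable either. ∎

## VI. Converse for Noisy Cribbing

We prove part 1 of Proposition 4. Take codes of rate $R$ for a message $M$ of Encoder 1, with vanishing error probability. Throughout this section, all entropies and posteriors are conditioned on $F^n$, which is omitted from the notation.

Let $\Xi_i=(U_i,S_i,N_i)$, $\Pi^i=(J^i,T^i)$ and $\Pi=\Pi^n$. In both cases:

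- $(B_i,A_i,X_i')$ is a function of $(M,J^{i-1})$;
- $T_i$ is a function of $(M,J^i)$;
- $J_i$ is a function of $(T^{i-1},\Xi^{i-1})$ and the flags.

Reveal $J_1,T_1,J_2,T_2,\dots$ in order. Each $J_i$ restricts only $\Xi^n$, and each $T_i$ restricts only $M$. By induction we obtain the following property.

**(P)** At every stage, $M$ and $\Xi^n$ are conditionally independent, and each new symbol changes the posterior of only one of them.

For quantities $\xi_i$ attached to the slots, write $\bar E\xi=(n\rho)^{-1}\sum_iE[F_i\xi_i]$. This is an average over a random active slot. Let $\bar P$ be the corresponding probability.

*Step 1: Two deficits.* Define the nonnegative quantities

$$\Delta_1=n(\log18+3+\rho\log100)-H(\Pi,V^n),\qquad \Delta_2=\sum_iH(J_i|M,Y^{i-1}).$$

Then

$$
n(R-\epsilon_n)\overset{(a)}\le H(Y^n)-H(Y^n|M)\overset{(b)}\le(nh_1-\Delta_1)-(nh_0+\Delta_2).
$$

Step (a) is Fano's inequality, with $\epsilon_n\to0$. Step (b) holds because, given $(M,Y^{i-1},J_i)$, the inputs at time $i$ are fixed and $Y_i$ is equivalent to $(W_i,V_i)$. With $\kappa=(C^*-R+\epsilon_n)/\rho$, we get

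$$\Delta_1+\Delta_2\le n\rho\kappa.\tag{9}$$

*Step 2: $V$ is nearly unbiased.* For an active slot $i$, let

$$b_{\sigma,j}=E\big[(-1)^{A_{i,\sigma}}u_{\sigma,j}(S_i,B_i)\,\big|\,\Pi\big].$$

By Pinsker's inequality, the posterior entropy of $V_i$ given $\Pi$ is at most $\log100-(\delta^2/100)\sum_{\sigma,j}b_{\sigma,j}^2$. Also $H(\Pi,V^n)\le n(\log18+3)+\sum_iH(V_i|\Pi)$. Therefore (9) gives

$$\bar E\sum_{\sigma,j}b_{\sigma,j}^2\le100\kappa/\delta^2.\tag{10}$$

*Step 3: Some tag is usually known.* We have

$$
\begin{aligned}
I(\Pi;N^n|U^n,S^n)&\ge H(\Pi)-H(\Pi|\Xi^n)-H(U^n,S^n)\\
&\ge n\rho(1-\delta)-\Delta_1.
\end{aligned}\tag{11}
$$

The second line uses $H(\Pi)\ge n(\log18+3)-\Delta_1$, the bound $H(\Pi|\Xi^n)\le H(T^n)\le3n$, and (8).

Order the pairs $k=(i,\sigma)$ with $i$ active lexicographically. Write $A_k=A_{i,\sigma}$, let $N_k=(N_{k,0},N_{k,1})$ be the corresponding two noise bits, and put $\Omega_k=(\Pi,U^n,S^n,N_{<k})$. For a given value of $\Omega_k$, use the posterior of $N_k$ to define

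$$\iota_k=2-H(N_{k,0},N_{k,1}),\qquad \chi_k(t)=1-H(N_{k,1-t}|N_{k,t}).$$

The left side of (11) equals $E\sum_k\iota_k$. Elementary entropy inequalities give

$$\iota_k\le\chi_k(0)+\chi_k(1),\qquad \iota_k\le1+\chi_k(t)\quad(t=0,1).\tag{12}$$

Let $N'_k=N_{k,1-A_k}$ be the bit that does not enter $W_i$. Since $A_i$ is determined before $N_i$ is drawn, the bits $N'_k$ are independent and uniform given $(M,W^n)$. Therefore

$$
\begin{aligned}
\Delta_2&\overset{(a)}=\sum_iH(J_i|M,\Pi^{i-1},W^{i-1})\ \ge\ H(\Pi|M,W^n)\\
&\ge I(\Pi;N'|M,W^n)\ \overset{(b)}\ge\ E\sum_k\chi_k(A_k).
\end{aligned}\tag{13}
$$

For (a), the randomness in $V^{i-1}$ is never observed by an encoder, so $V^{i-1}$ is independent of $J_i$ given $(M,\Pi^{i-1},W^{i-1})$.

For (b), apply the chain rule and note that $(\Pi,M,W^n,N'_{<k})$ determines $(\Omega_k,M,N_{k,A_k})$. By (P), $M$ is independent of $N_k$ given $\Omega_k$. Hence $H(N'_k|\Omega_k,M,N_{k,A_k})=1-E\chi_k(A_k)$.

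Fix $0<\gamma<1/24$. Call a tag *known* if $\min_tP(A_k=t|\Pi)\le\gamma$. By (P), the law of $A_k$ given $\Omega_k$ equals its law given $\Pi$. Use the first bound in (12) for unknown tags and the second for known tags. This gives

$$\iota_k\le\mathbf 1\{A_k\text{ known}\}+\gamma^{-1}E[\chi_k(A_k)|\Omega_k].$$

Let $\nu$ be the number of known tags in a slot. Combining the last inequality with (9), (11) and (13),

$$\bar E\nu\ge1-\delta-\kappa/\gamma.\tag{14}$$

*Step 4: The posteriors approach $\mathcal K$.* For an active slot $i$, let $p$ be the law of $S_i$ given $\Pi$, and let $q=P(B_i=1|\Pi)$. Call the slot *good* if all $|b_{\sigma,j}|\le\gamma$. By (10), it fails to be good with $\bar P$-probability at most $100\kappa/(\delta\gamma)^2$.

Suppose the slot is good and tag $\sigma$ is known. By (P), $S_i$ is independent of $(A_i,B_i)$ given $\Pi$. It follows that

$$|q-\sigma/4|\le3\gamma,\qquad |\langle u_{\sigma,j},p\rangle|\le\frac{\gamma}{1-2\gamma}\le2\gamma\quad(j\ge1).\tag{15}$$

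Since $3\gamma<1/8$, a good slot has at most one known tag. Always $\nu\le5$, so (14) yields

$$\bar P(\text{good and }\nu=1)\ge1-\delta-\frac\kappa\gamma-\frac{500\kappa}{(\delta\gamma)^2}.$$

Take $\Phi$ from Lemma 3. By compactness, (15) implies $\Phi(p,q)\le\zeta(\gamma)$, where $\zeta(\gamma)\to0$ as $\gamma\to0$. Thus

$$\bar E\,\Phi(p,q)\le\zeta(\gamma)+\|\Phi\|_\infty\Big(\delta+\frac\kappa\gamma+\frac{500\kappa}{(\delta\gamma)^2}\Big).\tag{16}$$

On the other hand, given $\Pi^{i-1}$, the law of $S_i$ is $\alpha$ and $B_i$ is a function of $M$. From then on the two posteriors are martingales, and by (P) only one moves at each step. Separate convexity and Jensen's inequality give

$$\bar E\,\Phi(p,q)\ge\mu:=\min_{q'}\Phi(\alpha,q')>0.$$

The function $\Phi$ does not depend on $\delta$. Choose $\gamma$ and $\delta$ so that $\zeta(\gamma)+\delta\|\Phi\|_\infty\le\mu/2$. Then (16) forces $\kappa\ge c$ for some $c>0$ independent of $n$ and $\rho$. Letting $n\to\infty$ gives $R\le C^*-c\rho$. ∎

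## VII. Achievability for Noisy Cribbing

We prove part 2 of Proposition 4, first in Case D. Fix a dyadic $s$ and $\delta\in(0,1/2]$. We use blocks of $n_0=L+r$ slots, where $r$ is even. In the last $r$ slots, Encoder 1 writes a table that Encoder 2 reads through its selectors.

*Code construction.* Draw independent uniform variables $\Psi_\ell,\Psi'_\ell\in\{0,1\}^2$ and $K_\ell\in\{0,1\}$ for $1\le\ell\le r$. Also draw uniform tags $A$ and a uniform bit $B^{(r+1)}$. Interpret $\Psi_\ell$ as a map on $\{0,1\}$:

- For odd $\ell$, it is the identity or the flip, each with probability $1/2$.
- For even $\ell$, it is the constant 1 with probability $1/2$, and the identity or the flip with probability $1/4$ each.

Set $B^{(\ell)}=\Psi_\ell(B^{(\ell+1)})$ and $B=B^{(1)}$. The law of $\Psi_\ell(b)$ does not depend on $b$. It is $\mathrm{Bern}(1/2)$ for odd $\ell$ and $\mathrm{Bern}(3/4)$ for even $\ell$. Consequently,

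$$P(B=1|\Psi_1,\dots,\Psi_{\ell-1})=\sigma_\ell/4,$$

where $\sigma_\ell$ is a walk on $\{0,\dots,4\}$. It starts at $\sigma_1=2$, moves to a neighbor at each step, and is absorbed at 0 and 4. The entries in table slot $\ell$ are

$$T^{\rm c}_\ell=(\Psi_\ell,K_\ell),\qquad T^{\rm s}_\ell=\big(\Psi'_\ell,\ A_{\sigma_\ell}\oplus K_1\oplus\dots\oplus K_{\ell-1}\big).$$

**Lemma 5.** For any fixed sequence of $r$ selectors, the $r$ symbols read are independent and uniform. Given these symbols, the following hold.

- If the first stop is at $\ell$, then $A_{\sigma_\ell}$ is determined, $B\sim\mathrm{Bern}(\sigma_\ell/4)$, and the other four tags are uniform and independent of $B$.
- If there is no stop, all tags are uniform and independent of $B$.

*Proof.* The claims are immediate for the symbols read up to and including the first stop, and when there is no stop. It remains to show that later symbols are uniform and reveal nothing further.

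Each later stop symbol contains the key $K_j$ of the preceding stop slot. That key enters no symbol read earlier. Hence the later stop symbols are uniform and jointly independent of $A$, $B$ and all the other symbols read.

The remaining later symbols are pairs $(\Psi_j,K_j)$ with $j>\ell$. They could affect $B$ only through $B^{(\ell)}=\Psi_\ell(B^{(\ell+1)})$. But $\Psi_\ell$ was not read, and the law of $\Psi_\ell(b)$ does not depend on $b$. So these pairs are independent of $A$, $B$ and the first $\ell$ symbols. ∎

*Encoder 1.* In the first $L$ slots it repeats the pair $(B,A)$ and sends fresh uniform symbols $T^{\rm c}=T^{\rm s}$. In the last $r$ slots it sends the table, together with fresh uniform pairs $(B,A)$. All symbols $X'$ are independent and uniform.

*Encoder 2.* It has independent uniform default selectors $\tilde{\mathbf J}$. It sends these unless exactly one of the first $L$ slots is active. In that event it applies the following rule in the table slots, using the symbol $S$ of the active slot.

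Let $p$ be the current posterior of $S$ given the selectors and table symbols so far, initially $\alpha$. Before its first stop, Encoder 2 knows $\sigma_\ell$ and chooses $p'$ as follows.

| $\sigma_\ell$ | current $p$ | $p'$ |
|---|---|---|
| 2 | $e\otimes w_k$, with $e\in\{e_1,e_2,\frac12(e_1+e_2)\}$ | $e_0\otimes w_k$ |
| 1 | $e_0\otimes w_k$ | $e_1\otimes w_{k+1}$ |
| 3 | $e_0\otimes w_k$ | $e_2\otimes w_{k+1}$ |
| 0 | $e_1\otimes w_k$ | $p$ |
| 4 | $e_2\otimes w_k$ | $p$ |

In every row, $p-\theta p'\in L_{\sigma_\ell}$. Also $p-\theta p'\ge0$, because $w_k\ge2\theta w_{k+1}$, $e_1,e_2\le2e_0$ and $e\ge\theta e_0$.

Encoder 2 continues with probability $\theta p'(S)/p(S)$, and otherwise sends a uniform stop symbol. After its first stop it sends uniform selectors.

Given the past selectors and table symbols, the probability of continuing is $\theta=1/18$, so each selector is uniform. Continuing changes the posterior to $p'$, which shows by induction that the five rows cover every case. Stopping changes it to $(p-\theta p')/(1-\theta)\in L_{\sigma_\ell}$. The probability of never stopping is $\theta^r$.

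Lemma 5 also applies to these adaptive selectors. Indeed, given $S$ and the randomness of the rule, each selector is a function of the symbols already read.

Given the selectors and table symbols, $S$ is independent of $(B,A)$, and every $(-1)^{A_\sigma}u_{\sigma,j}(S,B)$ has mean zero. For $\sigma\ne\sigma_\ell$, or if there is no stop, this is because the tag is uniform. For $\sigma=\sigma_\ell$ it follows from the posteriors of $S$ and $B$. Thus the selectors and table symbols of the last $r$ slots, together with $V$ of the active slot, are jointly uniform.

Encoder 2 obtains the randomness for this rule from the $L-1$ uniform symbols $U$ in the inactive slots. For fixed $r$, this realizes the rule with a total variation error that vanishes as $L\to\infty$. Below, $\epsilon_L$ denotes quantities that vanish in this limit.

*Rate analysis.* Regard one block as one use of a memoryless relay channel. The source input $\mathbf X$ consists of all the choices of Encoder 1. The relay input is $\tilde{\mathbf J}$, and the outputs $\mathbf Z,\mathbf Y$ are the observations in the block. The rule above is part of this channel. The compress-forward bound [8], [21, Theorem 16.4] states that, for independent inputs and any function $\hat Z$ of $(\mathbf Z,\tilde{\mathbf J})$,

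$$n_0C\ge\min\big\{I(\mathbf X,\tilde{\mathbf J};\mathbf Y)-I(\mathbf Z;\hat Z|\mathbf X,\tilde{\mathbf J},\mathbf Y),\ I(\mathbf X;\mathbf Y,\hat Z|\tilde{\mathbf J})\big\}.$$

Let $\hat Z$ consist of the flags $\mathbf F$ and all the symbols $U,S$. If the rule is applied and first stops at $\ell$, include also the bit $N_{\sigma_\ell,A_{\sigma_\ell}}$ of the active slot. Encoder 2 knows this bit by Lemma 5.

Since $(\mathbf X,\mathbf Y)$ determines every $W$, it determines $\hat Z$. Also, $\mathbf Y$ is a function of $\mathbf X$, $\tilde{\mathbf J}$, $\mathbf F$ and the symbols $W,V$. So $H(\mathbf Y|\mathbf X,\tilde{\mathbf J},\mathbf F)\le n_0h_0$, and

$$n_0C\ge\min\big\{H(\mathbf Y|\mathbf F),\ H(\mathbf Y,\hat Z|\tilde{\mathbf J},\mathbf F)\big\}-n_0h_0.\tag{17}$$

For a flag pattern $f$ with $|f|$ active slots, put

$$h(f)=n_0(\log18+3+\log m)+|f|\log100.$$

Then $Eh(\mathbf F)=n_0h_1$. For fixed $L$ and $r$, patterns with $|f|\ge2$ contribute $O(\rho^2)$.

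For the first entropy in (17), $\mathbf Y$ is uniform if no slot is active. It is also uniform if the only active slot is among the last $r$, since the tags there are fresh. If the only active slot is among the first $L$, the joint uniformity shown above gives entropy at least $h(f)-\epsilon_L$. Hence

$$H(\mathbf Y|\mathbf F)\ge n_0(h_1-\rho\epsilon_L)-O(\rho^2).\tag{18}$$

For the second entropy, fix $f$ with $|f|\le1$ and apply the chain rule in the following order.

1. The symbols $U,S$ contribute $n_0\log18-|f|(1-\delta)$, by (8).
2. The symbols $T$ contribute $3n_0$, by Lemma 5.
3. The extra bit of $\hat Z$ contributes the probability that it is present.
4. The symbols $V$ contribute at least $|f|(\log100-\delta^2)$, because a sign with mean $x$ has entropy at least $1-x^2$.
5. The symbols $X'+W$ contribute $n_0\log m$.

For $|f|=0$ the total is $h(f)$. For $|f|=1$, averaged over the position of the active slot, it is at least

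$$h(f)+\delta-\delta^2-1+\frac L{n_0}(1-\theta^r-\epsilon_L).$$

Fix $r$ with $\theta^r<\delta-\delta^2$. For all large $L$, this quantity is at least $h(f)$. The second entropy is then at least $n_0h_1-O(\rho^2)$.

Together with (17) and (18), this gives

$$C\ge C^*-\rho\epsilon_L-O(\rho^2).$$

Letting $\rho\to0$ and then $L\to\infty$ proves the claim in Case D.

*Achievability for Case C.* Replace each table slot by two slots. In the first, Encoder 2 sends the selector and Encoder 1 sends a fresh uniform $T$. In the second, Encoder 1, having cribbed the selector, sends the selected entry, while Encoder 2 sends a default selector. The added symbols are independent and uniform, and cribbing within a block is part of the block channel. The same analysis applies with $n_0=L+2r$. ∎

## VIII. Conclusions and Further Research Directions

For deterministic cribbing, the regions of [2] remain exact under arbitrary look-ahead, and they satisfy an exponential strong converse. For noisy cribbing no comparable formula exists. In particular, every inner or outer bound on the relay capacity with bounded auxiliary alphabets is loose on some channel.

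Theorem 2 does not exclude formulas with unbounded auxiliary alphabets, or algorithms that approximate the capacity. Our construction uses cribbing noise that also affects the receiver, and we do not know whether Theorem 2 holds when $Z_1$ and $Y$ are conditionally independent given the inputs. The remaining question raised in [2], deterministic cribbing with message-dependent actions, is not settled here.
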